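# Normal forms of area-preserving maps at a parabolic point: a sharp Gevrey dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gelfreich and Gelfreikh constructed a unique formal normal form $y^2/2+U(x,\varepsilon)$, $U=bx^n+\cdots$, for families of area-preserving maps at a parabolic fixed point. For real-analytic families we construct a unique normal form of this shape which, together with the normalizing transformation, is Gevrey of order $2/(n-2)$ in $x$. We prove that there are only two possibilities. Either the family is analytically conjugate to its normal form, or the normal form diverges with exactly this Gevrey order. In particular, convergence of the formal invariants is equivalent to analytic integrability. The second alternative holds for every polynomial map.

## 1. Introduction

Let $F=F_\varepsilon(z)$, $z=(x,y)$, $\varepsilon\in\mathbb R^m$, $m\ge0$, be a real-analytic family of area-preserving maps. We assume:

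**(H)** The origin is an isolated fixed point of $F_0$, and $DF_0(0)$ is a non-trivial Jordan block with eigenvalue $1$.

Then $F$ is the time-one map $\Phi_h^1$ of a formal Hamiltonian $h(z,\varepsilon)$. Hamiltonians are considered modulo series in $\varepsilon$ alone, and with this convention $h$ is unique.

### Previous results

Gelfreich and Gelfreikh [GG, Theorems 1 and 2], extending Baider and Sanders [BS], reduce $h$ for $m\le1$ to a unique form $y^2/2+U(x,\varepsilon)$. Here $U(x,0)=bx^n+\cdots$, $b\neq0$, $n\ge3$, and $U$ omits the powers $x^k$ with $k\equiv-1\pmod n$. Their hypothesis $n<\infty$ is equivalent to the fixed point being isolated. Their result is purely formal. The closest analytic results that I know are the following.

* If $h$ converges, analytic normal forms exist, by Françoise [F] and Martynchuk and Vũ Ngọc [MV].
* Generators of maps tangent to the identity are Gevrey [BL]. For the Hénon map the formal separatrix diverges [GS], and hence so does $h$. This obstructs convergence of the normalization, but does not decide whether the invariants converge.
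* Ribón [R] showed that some complex unipotent germs are not formally conjugate to the time-one map of an analytic vector field.
* At non-resonant elliptic points, Krikorian [K] proved that the Birkhoff normal form is divergent in general, deciding the alternative of Pérez-Marco [P]. He showed that, for twist maps, convergence forces the complement of the invariant curves to have unusually small measure. He asked whether, for Diophantine frequencies, a convergent non-degenerate normal form implies integrability.

We answer the parabolic counterpart of this last question, and determine the exact Gevrey order of the invariants of every non-integrable family satisfying (H).

### Results

Put $p=n-2$. Give $x,y,\varepsilon_i$ the weights $2,n,2n$, and write $\lambda\cdot z=(\lambda^2x,\lambda^ny)$. By truncating the transformation of [GG] for $F_0$, we may assume after an analytic area-preserving change of variables that
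$$h=H_0+\text{terms of higher weight},\qquad H_0=y^2/2+bx^n.$$
A change of variables is *near-identity* if it changes $x$ and $y$ by terms of higher weight.

The *type* of a series $\sum f_j\lambda^j$ with coefficients in a Banach space is
$$\limsup_{j\to\infty}\big(\|f_j\|/j!^{1/p}\big)^{1/j}.$$
The series is *Gevrey* if its type is finite. For a series in $(z,\varepsilon)$, we take $f_j$ to be its part of weight $j$, with the supremum norm on the unit polydisc. Convergent series, and series of any smaller Gevrey order, have type zero.

A potential $U=bx^n+(\text{higher weight})$ with $U(0,\varepsilon)=0$ is *balanced* if the $n$ small roots of $U(x,\varepsilon)=E$ have sum zero identically in $(E,\varepsilon)$. Formally, this means that the Weierstrass polynomial of $U-E$ has no term in $x^{n-1}$.

**Theorem A.** *Under (H) there is a near-identity formal canonical change $\phi$ such that $h\circ\phi=y^2/2+U(x,\varepsilon)$, where $U$ is balanced and both $U$ and $\phi$ are Gevrey. The balanced potential is unique up to $x\mapsto-x$, even when arbitrary formal canonical changes are allowed.*

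**Theorem B.** *Under (H) the following are equivalent.*

1. *$U$ has type zero.*
2. *$U$ converges.*
3. *$F$ is conjugate, by a formal canonical change, to the time-one map of an analytic Hamiltonian with an equilibrium at the origin for $\varepsilon=0$.*
4. *$h\circ\psi$ has type zero for some near-identity formal canonical change $\psi$.*
5. *$F$ has an analytic first integral which is not a function of $\varepsilon$ alone.*
6. *$h$, $U$ and $\phi$ all converge, where $\phi$ is the change constructed for Theorem A.*

Thus, for a non-integrable family, $U$ has finite positive type. By item 4, no other normalization, including that of [GG], has a smaller Gevrey order.

**Corollary C.** *If $F_0$ satisfies (H) and extends to an entire map of $\mathbb C^2$, then $U(x,0)=\sum u_kx^k$ satisfies*
$$0<\limsup_{k\to\infty}\big(|u_k|/k!^{2/(n-2)}\big)^{1/k}<\infty.$$

This applies to the Hénon maps $(x+y+x^{n-1},\,y+x^{n-1})$ for all $n\geq3$. Section 6 treats the multiplier $-1$ and shows that Theorem B is false for complex families.

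### Method

The main implication is $4\Rightarrow5$. We realize the invariants as asymptotic expansions attached to invariant curves of complex frequency. Such curves are studied in [CMS, FKT]. A growth bound on the invariants forces all resonant terms to be superexponentially small, and it follows that $h$ has type zero. The idea of detecting resonances through holomorphic extension of a frequency map is related to [K]. Finally, we show that type zero implies convergence of $h$.

Besides standard complex analysis, we use two published results.

* **[DK].** If all positive powers of a Laurent polynomial in one variable $\zeta$ have zero constant term, then it is a polynomial in $\zeta$ or a polynomial in $\zeta^{-1}$.
* **[A].** A formal solution of a system of analytic equations can be approximated to any finite order by a convergent solution.

## 2. Proof of Theorem A

**Lemma 1.** *Let $\Psi$ be a holomorphic map between Banach spaces, defined near $f_0$. If $f=\sum f_j\lambda^j$ is convergent, Gevrey, or of type zero, then so is $\Psi(f)$.*

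*Proof.* The convergent case is clear. Suppose $\|f_j\|\le C\kappa^jj!^{1/p}$. For positive integers with $j_1+\dots+j_l=j$ we have $j_1!\cdots j_l!\le j!/l!$. Hence the $j$-th coefficient of $\Psi(f)$ has norm at most $(2\kappa)^jj!^{1/p}\sum_l(C_\Psi C)^l/l!^{1/p}$. The last sum converges for every $C$. ∎

**Lemma 2.** *The series $h$, normalized by $h(0,\varepsilon)=0$, is Gevrey.*

*Proof.* This is the usual estimate for a formal logarithm; compare [BL]. In the variables scaled by $\lambda$, the map is $F_\lambda=\mathrm{id}+O(\lambda^p)$. Its generator is $\sum_{k\ge1}(-1)^{k-1}\delta^k(\mathrm{id})/k$, where $\delta g=g\circ F_\lambda-g$. Cauchy estimates on nested polydiscs give $\|\delta^k(\mathrm{id})\|\le(Ck|\lambda|^p)^k$ for $|\lambda|^p\le c/k$. Only $k\le j/p$ contribute to the coefficient of $\lambda^j$. Cauchy's estimate on $|\lambda|^p=c/j$ therefore bounds this coefficient by $C(j/c)^{j/p}$. ∎

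**Existence.** Let $H$ be holomorphic and close to $H_0$ on the unit polydisc. We normalize it on a fixed smaller polydisc, following [F, MV] and adding a balancing step. The parameter is suppressed.

Solve $H_y=0$ for $y=y_0(x)$. Put $V(x)=H(x,y_0(x))$ and $Y=\sqrt{2(H-V)}$, taking the holomorphic branch close to $y$. Then
$$H=Y^2/2+V(x),\qquad dx\wedge dy=f\,dx\wedge dY,\qquad f=\sum f_i(x)Y^i.$$
Let $L=Y\partial_x-V'\partial_Y$ and $\mathcal I=\int_0^x$. Define $g=\sum g_i(x)Y^i$ by
$$g_{i-1}=\sum_{l\ge0}(i+1)(i+3)\cdots(i+2l-1)\,(\mathcal IV')^l\,\mathcal If_{i+2l},\qquad i\ge1.$$
The numerical factor is at most $2^{i+2l}l!$, while $(\mathcal IV')^l$ contributes $(C|x|)^l/l!$. So the series converge on a smaller polydisc. Since $g_{i-1}'-(i+1)V'g_{i+1}=f_i$, we have $f=a(x)+Lg$ for some function $a$.

Let $G(E)$ be the average of $\mathcal Ia$ over the $n$ small roots of $V=E$. It is holomorphic, being a contour integral. Set
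$$X=\mathcal Ia-G(V),\qquad g^*=-\int_0^YG'(H-\eta^2/2)\,d\eta.$$
Then $Lg^*=G'(V)V'$, and therefore
$$dx\wedge dy=dX\wedge dY+d(g+g^*)\wedge dH.$$
Apply Moser's path method with the primitive $(g+g^*)\,dH$. Its vector field is tangent to the levels of $H$, so it gives an $H$-preserving diffeomorphism between the two area forms. This yields canonical coordinates in which the potential is $V\circ X^{-1}$. After subtracting a constant, this potential is balanced, by the definition of $G$.

Every step depends holomorphically on $H$, preserves reality, commutes with weighted scaling, and is trivial for $H=H_0$. Substitute the formal series $H=\lambda^{-2n}h(\lambda\cdot z,\lambda^{2n}\varepsilon)$. Scaling equivariance shows that the resulting coefficients are weighted homogeneous polynomials, so they define $U$ and $\phi$. By Lemmas 1 and 2 these are Gevrey. Moreover,
$$\text{if }h\text{ converges, then }U\text{ and }\phi\text{ converge.}\tag{1}$$

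**Uniqueness.** Let $(X,Y)$ be a formal canonical change between two normal forms. They have the same $n$, since $n-1$ is the Milnor number. At $\varepsilon=0$, the quadratic terms show that the linear part is $\pm(x+cy,y)$. Setting $y=0$ gives $Y(x,0)^2=O(x^n)$. For even $n$, the coefficient of $x^{n/2}y$ excludes a term $x^{n/2}$ in $Y$. So, up to sign, the change is near-identity.

A near-identity change preserves the formal actions $\oint y\,dx$ of the scaled level curves, as one sees by truncation. Let $\delta U$ be the part of lowest weight in the difference of the potentials, including any additive series in $\varepsilon$. Let $x_i$ be the roots of $bx^n=E$.

At lowest order the sum of the roots changes by $-\sum_i\delta U(x_i)/(nbx_i^{n-1})$. Hence $\delta U$ has no monomial $x^k\varepsilon^\beta$ with $k\equiv-1\pmod n$. The actions change by $-\oint\delta U\,dx/y$. On the cycle associated with adjacent roots $x_1,x_2$,
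$$\oint \frac{x^k\,dx}y=\frac{2(x_2^{k+1}-x_1^{k+1})}{\sqrt{2E}}\int_0^1\frac{s^k\,ds}{\sqrt{1-s^n}},$$
which is non-zero for all remaining $k$. Thus $\delta U=0$. ∎

## 3. Invariant tori of complex frequency

### 3.1. Coordinates

**Lemma 3.** *Outside finitely many real-time trajectories, the complex curve $\mathcal C=\{H_0=-1\}$ is a union of cylinders $\{|\operatorname{Im}\theta|<\rho_0\}/\mathbb Z$. On each cylinder $\dot\theta$ is a positive constant, and complex conjugation acts by $\theta\mapsto\bar\theta+c_0$ with $2c_0\in\mathbb Z$.*

*Proof.* Slit the $x$-plane radially from the roots of $1+bx^n$ to infinity. The Schwarz–Christoffel integral $\xi=\int_0^x(1+bx^n)^{-1/2}dx$ maps it onto a regular $n$-gon symmetric about the real axis. The roots go to the midpoints of the sides. Thus $\mathcal C$ consists of two copies of this polygon without vertices, with corresponding sides glued by half-turns about their midpoints.

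The flow is $\dot\xi=\pm i\sqrt2$. A vertical chord missing the vertices joins conjugate points $\bar a+\bar v$ and $a+v$, where $a$ is the midpoint of a side. The trajectory continues in the other copy from $a-v$ to $\bar a-\bar v$, and closes up. So each pair of distinct conjugate sides gives a cylinder. Conjugation exchanges the copies and conjugates $\xi$, and hence preserves each cylinder. It is an antiholomorphic involution commuting with the real flow, so it has the stated form. ∎

Fix a cylinder and $0<\rho<\rho_0$. Fix also a large integer $D>2n$, depending only on $n$. **In Sections 3–5 the parameter has weight $D$:** we write $\varepsilon=\lambda^De$, with $e$ in any fixed polydisc. Increasing the weight preserves type zero.

Let $h_*$ be a sufficiently high polynomial truncation of $h(z,0)$. Then $F$ is the time-one map of a real Hamiltonian
$$H=h_*(z)+R(z,t,\varepsilon),\qquad R=O(|z|^D+|\varepsilon|),$$
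which is holomorphic in $(z,\varepsilon)$ and smooth and $1$-periodic in $t$. To obtain it, write the generating function of $\Phi_{h_*}^{-1}\circ F$ as $xY+\Sigma$. Multiply $\Sigma$ by a smooth function equal to $0$ near $t=0$ and to $1$ near $t=1$, and compose the resulting isotopy with $\Phi_{h_*}^t$.

A strip slightly wider than $|\operatorname{Im}\theta|\le\rho$ continues to a holomorphic family of parametrizations $Z(\theta,\lambda)$, by normalized time, of cylinders in $\{\lambda^{-2n}h_*(\lambda\cdot z)=-1\}$. Shifting the origin of $\theta$, we can arrange that
$$\overline{Z(\theta,\lambda)}=Z(\bar\theta+c_0,\bar\lambda).\tag{2}$$
Use the coordinates $z=\lambda\cdot Z(\theta,\lambda)$ and put $I=\oint y\,dx$. Then $(\theta,I)$ are canonical and $H=N(I)+R$. The functions
$$I,\qquad\omega=N'(I),\qquad N''(I)$$
are respectively $\lambda^{n+2}$, $\lambda^p$, $\lambda^{-4}$ times non-vanishing real-analytic germs, and $\omega>0$ for $\lambda>0$. We use any of $\lambda$, $I$, $\omega$ and $T=\lambda^{-p}$ as a local coordinate. All assertions are for sufficiently small $\lambda$.

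We call a quantity *small* if it is $O(|\lambda|^{D-C})$, with an exponent $C$ depending only on $n$. Finitely many such exponents occur, and $D$ is chosen much larger than all of them. A quantity is *negligible* if it is $O(e^{-A|T|})$ for every $A$.

### 3.2. The invariance equation

Let $\mathcal A_\rho$ be the Banach algebra of series $f=\sum f_{kl}e^{2\pi i(k\theta+lt)}$ with norm $\|f\|_\rho=\sum|f_{kl}|e^{2\pi\rho|k|}$. Write $\langle f\rangle=f_{00}$. For $K\le\infty$, let $\mathcal M_K$ multiply the modes with $0<|k|\le K$ by $(\omega+l/k)^{-1}$ and annihilate the others. Consider
$$u=-\mathcal M_K\,g(u),\qquad g(u)=H(\theta,I+u,t)-N(I)-\omega u.\tag{3}$$

**Lemma 4.** *Let $H=N(I)+R$ be any Hamiltonian holomorphic on a disc of radius $r$ about $I$, with $|N''|\le B$ and $\|R\|_\rho\le\eta$ there, where $\rho\geq0$. Suppose $|\omega+l/k|\ge\gamma$ for $0<|k|\le K$ and all $l$. For a suitable absolute constant $c$, assume*
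$$\eta\le c\gamma r,\qquad 2\|\mathcal M_KR(I)\|_\rho\le c\min(r,\gamma/B).$$
*Then the right side of (3) is a $\frac12$-contraction of the ball of radius $c\min(r,\gamma/B)$. Its fixed point $u^K$ depends holomorphically on the parameters, and $\|u^K\|_\rho\le2\|\mathcal M_KR(I)\|_\rho$. If the hypotheses hold for some $K'>K$, then for $\rho'<\rho$,*
$$\|u^{K'}-u^K\|_{\rho'}\le2e^{-2\pi(\rho-\rho')K}\|u^{K'}\|_\rho.\tag{4}$$

*Proof.* We have $\|\mathcal M_K\|\le1/\gamma$. By Taylor expansion, $g$ has Lipschitz constant at most $C(B\|u\|+\eta/r)\le\gamma/2$ on the ball. For (4), observe that $u^{K'}$ solves the equation for $u^K$ up to its own modes with $|k|>K$. ∎

Define
$$\alpha^K=N+\langle g(u^K)\rangle,\qquad\Omega^K=\partial_I\alpha^K,$$
where the derivative is taken at fixed $\varepsilon$. Define a function $h^K$ on phase space by
$$h^K\big(\theta,I+u^K(\theta,0;I)\big)=\alpha^K(I).\tag{5}$$

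For our $H$, Lemma 4 applies for every $K$ if $|\operatorname{Im}\omega|\ge|\omega|^4$. It also applies, with $\gamma=|\omega|$, if $K|\omega|\le1/2$. In both cases $u^K$ is small. By (4) and Cauchy estimates, on slightly smaller domains,
$$|\Omega^{K'}-\Omega^K|+|h^{K'}-h^K|\le Ce^{-cK}\qquad(K'>K).\tag{6}$$

For $K=\infty$, equation (3) says that $u$ has zero mean in $\theta$ and that $\partial_tu+\partial_\theta[H(\theta,I+u,t)]=0$. Equivalently, the Poincaré–Cartan form is closed on the graph of $I+u$, with periods $I$ and $-\alpha^\infty$.

### 3.3. Asymptotics

**Lemma 5.** *Let $f^K(\lambda)$ be either $\Omega^K$ or $h^K(\lambda\cdot z)$, with $z$ in a compact subset of the strip $|\operatorname{Im}\theta|<\rho$ of $\mathcal C$. There is a series $\hat f=\sum f_j\lambda^j$, with partial sums $S_J=\sum_{j<J}f_j\lambda^j$, such that for large $J$*
$$|f^\infty-S_J|\le Ce^{-J/p}\qquad(|T|\ge C_0J)\tag{7}$$
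*on every closed subsector of $0<|\arg T|<\pi$. The constant $C_0$ is independent of the subsector.*

*In the first case $\hat f=\hat\Omega$ is the frequency of $h$ on its formal level curve of action $I$. In the second case $\hat f=h(\lambda\cdot z,\lambda^De)$, up to an additive series in $\varepsilon$.*

*Proof.* The functions $f^K$ are holomorphic and uniformly bounded on $0<|\lambda|\le r_K=c_1K^{-1/p}$, so they extend to $0$. By (6) their Taylor coefficients $f_j^K$ converge to limits $f_j$, and
$$|f_j-f_j^K|\le C\sum_{L>K}e^{-cL}r_L^{-j}.$$
Choose $K=\lceil2J/(cp)\rceil$, so that $(L/K)^{J/p}\le e^{cL/2}$. For $|\lambda|\le r_K/3$ we get
$$|f^K-S_J|\le C3^{-J}+C\sum_{L>K}e^{-cL/2}\le Ce^{-J/p}.\tag{8}$$
Together with (6), this proves (7).

The limiting Taylor series of $u^K$ solves (3) formally, with $K=\infty$ and the multipliers expanded in $\lambda$. A formal solution which is $O(\lambda^{n+3})$ is unique, since the right side of (3) raises the order of a difference of such series.

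We obtain such a solution by taking the formal level curve of $h$ of action $I$ and transporting it by the flow of $H$ for $0\le t\le1$. It closes up because $h\circ F=h$. Compute the period $-\alpha$ along the $H$-trajectory from $z$ to $F(z)$, returning along the level curve. The result is $\alpha=h(z)+a_h(z)-a_H(z)$, where $a_H=\int_0^1(y\,dx-H\,dt)$ along the $H$-trajectory, and similarly for $a_h$. Both actions have differential $F^*(y\,dx)-y\,dx$, so their difference depends only on $\varepsilon$. This gives both identifications. ∎

From now on we include the series $a_h-a_H$, which is independent of the cylinder, in $h$.

**Assume item 4 of Theorem B until the end of Section 5.** The formal frequency is invariant under near-identity canonical changes. It equals $\lambda^p$ times a holomorphic function of the scaled Hamiltonian and the scaled action. Computing it from $h\circ\psi$ and applying Lemma 1, we find that
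$$\hat\Omega\text{ has type zero.}\tag{9}$$

## 4. The Hamiltonian has type zero

### 4.1. Counterterms

We use counterterms in the manner of Moser. Fix $M\ge4$. Let $\omega_0>0$ tend to zero and put $K=\lfloor M/\omega_0\rfloor$. In this local construction $\varepsilon=O(\omega_0^{D/p})$ is held fixed as $I$ varies.

Fractions with denominator at most $K$ are $K^{-2}$-separated. Choose a disc $\Delta$ with real centre, lying between the discs of radii $\omega_0/4$ and $\omega_0/2$ about $\omega_0$, whose boundary has distance at least $1/(2K^2)$ from these fractions. A mode with $0<|k|\le K$ is *resonant* if $-l/k\in\Delta$. Let $I_{kl}$ be the action at which $\omega=-l/k$.

Now let the Fourier coefficients be holomorphic functions on $\Delta$, and use their supremum norms in $\|\cdot\|_\rho$. Modify $\mathcal M_K$ on the resonant modes to
$$f_{kl}\longmapsto\frac{f_{kl}(I)-f_{kl}(I_{kl})}{\omega(I)+l/k}.$$
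By the maximum principle the modified operator has norm at most $4K^2$. The same contraction therefore gives a small solution $v$ of the modified equation (3), holomorphic on all of $\Delta$ and in $\varepsilon$. Put
$$N^\flat=N+\langle g(v)\rangle,\qquad W=\sum_{\text{resonant}}g(v)_{kl}(I_{kl})\,e^{2\pi i(k\theta+lt)}.$$
The function $W$ is small in $\mathcal A_\rho$, and its modes have $|k|\ge1/(2\omega_0)$. Hence $\|W\|_0\le e^{-\pi\rho/\omega_0}$. For real $\varepsilon$, the symmetry (2) and uniqueness of $v$ give
$$|W_{kl}|=|W_{-k,-l}|.\tag{10}$$

Choose a periodic $\chi$ with $\partial_\theta\chi=v$, whose $\theta$-mean is chosen to cancel the modes $k=0$, $l\ne0$ of $g(v)$. Comparing Fourier coefficients gives
$$\partial_t\chi+H(\theta,I+\partial_\theta\chi,t)=N^\flat(I)+W+\Xi,$$
where $\Xi$ is the part of $g(v)$ with $|k|>K$.

Shrink $\Delta$ by $1/(4K^2)$. The relation $\theta'=\theta+\partial_I\chi$ can be inverted by contraction as $\theta=\theta'+\xi$, with $\xi$ small in $\mathcal A_{\rho/2}$. Here we use the inequality $\|f(\theta+\xi,t)\|_\sigma\le\|f\|_{\sigma+\|\xi\|_\sigma}$. Thus the generating function $\theta I+\chi$ transforms $H$ into $H^\flat=N^\flat+R^\flat$, where $R^\flat=(W+\Xi)(\theta'+\xi,I,t)$ is small in $\mathcal A_{\rho/2}$, and
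$$\|R^\flat-W\|_0\le(\text{small})\cdot\big(\|W\|_0+e^{-\pi\rho K}\big).\tag{11}$$
The frequency $\omega^\flat=\partial_IN^\flat$ differs from $\omega$ by a small quantity.

Denote the objects of Section 3.2 for $H^\flat$ by $\alpha_\flat^{K'}$ and $\Omega_\flat^{K'}$. Where $|\operatorname{Im}\omega|\ge\omega_0^3$, we have $\alpha_\flat^\infty=\alpha^\infty$. Indeed, the transformation takes the invariant graph of $H^\flat$ to a small graph for $H$, and changes the Poincaré–Cartan form by an exact form. Uniqueness in Lemma 4 then applies. Consequently, in this region,
$$|\Omega_\flat^{K'}-\Omega^\infty|\le Ce^{-cK'}.\tag{12}$$

### 4.2. The frequency is close to a polynomial

**Lemma 6.** *Let $S_J$ be the partial sum of $\hat\Omega$ with $J=\lfloor1/\omega_0\rfloor$. Then $\Omega^\infty-S_J$ is negligible on*
$$|\omega-\omega_0|\le2\omega_0/3,\qquad|\operatorname{Im}\omega|\ge\omega_0^3.$$

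*Proof.* **Step 1: the region $|\operatorname{Im}\omega|\ge\varphi\omega_0$, for any fixed $\varphi>0$.** By (9), partial sums whose lengths are comparable to $|T|$ differ negligibly. So (7) gives
$$|\Omega^\infty-S_J|\le Ce^{-c|T|}\qquad(\sigma J\le|T|\le J/\sigma)$$
on closed subsectors. Here $c$ is independent of the subsector and of $\sigma>0$.

Write $\zeta=\pm iT$, with $\operatorname{Re}\zeta>0$. Given $A$, choose $\vartheta<\pi/2$ with $A\cos\vartheta\le c$, close enough to $\pi/2$ that $|\arg\zeta|\le\vartheta$ contains the region in question. Choose $\beta>1$ with $\beta\vartheta<\pi/2$, and put $A'=A/\cos\beta\vartheta$. Consider
$$(\Omega^\infty-S_J)\exp\big(A\zeta-A'(J/\sigma)^{1-\beta}\zeta^\beta\big)$$
on the truncated sector. It is bounded by $C$ on the two rays and on the outer arc, and by $Ce^{A\sigma J}$ on the inner arc. At points with $|\zeta|\asymp J$ the maximum principle gives
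$$|\Omega^\infty-S_J|\le C\exp\big(-A\operatorname{Re}\zeta+A\sigma J+O(A'\sigma^{\beta-1}J)\big).$$
Taking $\sigma$ sufficiently close to zero proves Step 1.

**Step 2: near a real frequency $\omega_1\in[\omega_0/3,5\omega_0/3]$.** Construct $H^\flat$ about $\omega_1$, with $M=4$. By (11), $\|R^\flat\|_0\le e^{-4c/\omega_1}$ for some $c>0$.

Given $A$, choose $M'$ so that (12) is $O(e^{-2A/\omega_1})$ for $K'=\lfloor M'/\omega_1\rfloor$. By Lemma 4 in $\mathcal A_0$, the function $f=\Omega_\flat^{K'}-S_J$ of $\omega^\flat$ is holomorphic and bounded by $1$ outside holes of radius $e^{-c/\omega_1}$ about the fractions $q_i$ with denominator at most $K'$.

Work on the disc $|\omega^\flat-\omega_1|\le\varphi\omega_1$, where $\varphi<1/20$, and set
$$Q=\prod_{|q_i-\omega_1|\le2\varphi\omega_1}\frac{\omega^\flat-q_i}{3\varphi\omega_1},\qquad L=\lceil2A/c\rceil.$$
We have $|fQ^L|\le1$ outside the holes, and $|fQ^L|\le e^{-A/\omega_1}$ on their boundaries. By Step 1 the latter bound also holds on the outer arcs where $|\operatorname{Im}\omega^\flat|\ge\varphi\omega_1/2$. In the full disc, these arcs have harmonic measure at least $1/5$ at every point of the concentric disc of half the radius. Hence $|fQ^L|\le e^{-A/(5\omega_1)}$ at such points outside the holes.

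Put $\nu=3\varphi\omega_1K'^2$. On either side of a given point, the successive factors of $Q$ after the nearest one have modulus at least $1/\nu,2/\nu,\dots$. Since $l!/\nu^l\ge e^{-\nu}$, we get $|Q|\ge\omega_0^6e^{-2\nu}$ when $|\operatorname{Im}\omega^\flat|\ge\omega_0^3/2$.

Choose $\varphi$ so that $6L\varphi M'^2\le A/10$. Then $|f|\le\omega_0^{-6L}e^{-A/(10\omega_1)}$ at these points. As $A$ is arbitrary, (12) and Step 1 finish the proof. ∎

### 4.3. The counterterms are superexponentially small

**Lemma 7.** *For $\rho'<\rho$ there is $c>0$, independent of $M$, such that $\|W\|_{\rho'}\le e^{-cK}$ once $\omega_0$ is below a threshold depending on $M$.*

*Proof.* First let $\varepsilon$ be real. Split $W$ according to the fraction $-l/k$. Let $W_*$ be the part of largest norm $\mu^2=\|W_*\|_0$, with fraction $\omega_*=-l_0/k_0$ in lowest terms. We claim that $\mu^2\le e^{-\pi\rho K}$.

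Suppose this fails along a sequence $\omega_0\to0$. Then $\|W\|_0\le K^2\mu^2$, and (11) gives $R^\flat=W+o(\mu^2)$ in $\mathcal A_0$. Recall also that $\mu^2\le e^{-\pi\rho/\omega_0}$.

The function $W_*/\mu^2$ is a Laurent polynomial of degree at most $2M$ in $\zeta=e^{2\pi i(k_0\theta+l_0t)}$. Along a subsequence it converges to a Laurent polynomial $V$. By (10),
$$V\ne0,\qquad V_0=0,\qquad|V_i|=|V_{-i}|.\tag{13}$$

Take $K'=\lfloor\omega_0^{-5/4}\rfloor$. Define $I_*$ by $\omega^\flat(I_*)=\omega_*$, put $a=\partial_I^2N^\flat(I_*)$, and choose $s$ with $as^2=\mu^2$. Consider the region
$$|I-I_*|\ge\Lambda|s|,\qquad\gamma:=|\omega^\flat-\omega_*|\le1/(2K'^2).$$
The divisors belonging to other fractions are at least $1/(2K'^2)$ there. Therefore
$$\|\mathcal M_{K'}R^\flat\|_0\le2\mu^2/\gamma+4K'^2K^2\mu^2\le(4/\Lambda+o(1))|s|.$$
So Lemma 4 applies in $\mathcal A_0$ throughout the region if $\Lambda$ is a large fixed number, with $B=2|a|$ and $r$ a fixed power of $\omega_0$.

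Put $I=I_*+sj$, with $|j|=\Lambda$. Let $w(\zeta;j)$ be the solution near zero of
$$jw+w^2/2+V=\langle w^2\rangle/2,\qquad\langle w\rangle=0.\tag{14}$$
It is holomorphic for $|j|\ge\Lambda$ and vanishes at infinity. Since $\omega^\flat-\omega_*=asj(1+o(1))$ and $K'/|k_0|\to\infty$, the function $sw$ solves (3) for $H^\flat$ up to $o(|s|)$. By contraction the true solution is $sw+o(|s|)$. Hence, uniformly on $|j|=\Lambda$,
$$\alpha_\flat^{K'}-N^\flat=\mu^2\big(\langle w^2\rangle/2+o(1)\big).\tag{15}$$

On the annulus $1/8\le K'^2|\omega^\flat-\omega_*|\le1/4$, the function $\Omega_\flat^{K'}-S_J$ is bounded. By (12) and Lemma 6 it is negligible on the part where $K'^2|\operatorname{Im}\omega^\flat|\ge1/16$. By the two-constants theorem it is negligible on the whole middle circle. Since $S_J$ is holomorphic inside this circle, integration by parts shows that
$$\oint\alpha_\flat^{K'}(I)\,(I-I_*)^l\,dI$$
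is negligible for each $l\ge0$. Our assumption $\mu^2>e^{-\pi\rho K}$ makes it $o(\mu^2|s|^{l+1})$.

Shrink the contour to $|j|=\Lambda$ and use (15). We obtain $\oint\langle w^2\rangle j^l\,dj=0$ for all $l\ge0$, and so $\langle w^2\rangle\equiv0$. Now (14) gives
$$\big\langle\sqrt{1-2V/j^2}\,\big\rangle\equiv1.$$
Thus every positive power of $V$ has zero constant term. By [DK] this contradicts (13), and the claim follows.

We have proved $\|W\|_0\le K^2e^{-\pi\rho K}$ for real $\varepsilon$. Also $W$ is holomorphic in $\varepsilon$, with $\|W\|_\rho\le1$. The two-constants theorem in each parameter, on a polydisc of twice the radius, gives $\|W\|_0\le e^{-cK}$ for complex $\varepsilon$. Hölder's inequality between the norms $\|\cdot\|_0$ and $\|\cdot\|_\rho$ completes the proof. ∎

### 4.4. The Borel transform is entire

**Proposition 8.** *The series $h$ has type zero.*

*Proof.* Let $z$ range over a compact subset of a cylinder, and choose $\rho'<\rho$ large enough that the strip $|\operatorname{Im}\theta|<\rho'$ contains this subset. Define $h^\flat$ by (5), using $(v,N^\flat)$.

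Off the real axis we have $v=-\mathcal M_\infty g(v)+\mathcal M_\infty(W+\Xi)$. By Lemma 7 and contraction,
$$|h^\flat-h^\infty|\le Ce^{-cM/\omega_0}\qquad\text{where }|\operatorname{Im}\omega|\ge\omega_0/100.$$
Let $\omega_0$ run through a geometric sequence of ratio $0.99$. By the two-constants theorem, a bound of the same form holds for differences of neighbouring functions $h^\flat$, also across the real axis. Each $h^\flat$ satisfies (7) on its domain. Indeed, the proof of (4) compares $v$ with any non-resonant truncation $u^K$, and (8) then applies.

Patch these functions and $h^\infty$, evaluated at $\lambda\cdot z$, by a partition of unity with bounded derivatives in $T$. Since $M$ is arbitrary, for any $A,\sigma>0$ we obtain a bounded smooth function $f(T)$ on the sector $|\arg T|\le\pi-\sigma$, $|T|$ large. It satisfies (7) throughout this sector, and $\bar\partial f=O(e^{-A|T|})$.

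Let $\Gamma_r$ be the Hankel contour formed by the two boundary rays and the arc $|T|=r$. For $|\arg\xi|<\pi/2-\sigma$ and $0<|\xi|<A$, put $\varpi=fe^{T\xi}\,dT/T$ and
$$\mathfrak B(\xi)=\frac1{2\pi i}\Big(\int_{\Gamma_r}\varpi+\iint_{|T|>r}d\varpi\Big),$$
where the double integral is over the sector. This is holomorphic in $\xi$, and independent of $r$ by Stokes' theorem. Take $r=C_0J$. Hankel's formula and (7) give
$$\Big|\mathfrak B(\xi)-\sum_{j<J}\frac{h_j(z,e)\,\xi^{j/p}}{\Gamma(1+j/p)}\Big|\le Ce^{-J/p+C_0J|\xi|}+o(1),$$
where $h_j$ is the part of $h$ of weight $j$. For $\xi$ near zero the right side tends to $0$ as $J\to\infty$. Therefore the series
$$B(z,e;\zeta)=\sum_jh_j(z,e)\,\zeta^j/\Gamma(1+j/p),$$
which converges near $0$ by (7), continues to the whole sector $|\arg\zeta|<\pi/(2p)$. The bounds are locally uniform in $(z,e)$.

The roots of unity $\vartheta^{2n}=1$ act on $\mathcal C$, and
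$$B(z,e;\vartheta\zeta)=B(\vartheta\cdot z,\vartheta^De;\zeta).$$
By Lemma 3 there is an open set of points $z\in\mathcal C$ for which every $\vartheta\cdot z$ lies in a cylinder. For these points $B$ continues to $2n$ equally spaced sectors of opening $\pi/p$. Since $p<n$, they cover the plane. The continuations agree, because their overlaps are connected and meet the disc of convergence. So $B$ is entire.

It follows that $|h_j|\le C_\kappa\kappa^j\Gamma(1+j/p)$ for every $\kappa>0$ on an open subset of $\mathcal C\times\mathbb C^m$. By homogeneity such bounds hold on an open subset of $\mathbb C^{2+m}$. Since $\deg h_j\le j$, passing to the unit polydisc costs only a factor $C^j$. ∎

## 5. From type zero to an analytic first integral

### 5.1. Formal invariant curves

**Lemma 9.** *Let*
$$G(s,w)=\big(s+s^{p+1}f(s,w),\ w+s^pg(s,w)\big),\qquad f(0)\ne0,$$
*be holomorphic near $0\in\mathbb C\times\mathbb C^l$. Every formal invariant curve $w=\hat w(s)$ of type zero, with $\hat w(0)=0$, converges.*

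*Proof.* We construct parabolic curves, in the spirit of Écalle and Hakim, and show that they glue. Let $w_N$ be the Taylor polynomial of $\hat w$ of large degree $N$.

*Sectorial curves.* Solving order by order, choose $t(s)\sim-1/(pf(0)s^p)$, a Laurent polynomial plus a multiple of $\log s$, such that
$$t\big(s+s^{p+1}f(s,w_N(s))\big)=t(s)+1+O(s^N).$$
On sectors use the coordinates $t$ and $W=t\,(w-w_N(s))$. In them,
$$G(t,W)=(t+1,W)+O\big(|W/t|+|t|^{-N/p}\big)\qquad(|W|\le2).$$
So $G^{\pm1}$ have local Lipschitz constants $1+C/|t|$ on $|W|\le1$. For sufficiently large $|t|$, the constant $C$ is independent of $N$.

For large $R$ let
$$V^\pm=\{t:\ |t\pm\sigma|\ge\max(R,|t|^{1/2})\text{ for all }\sigma\ge0\}.$$
Then $V^\pm\pm1\subset V^\pm$. On $V^\pm$ we have
$$\prod_{j=0}^L(1+C/|t\pm j|)\le|t\pm L|^{C_1},\tag{16}$$
with $C_1$ independent of $N$. By induction on $L$, the maps $t\mapsto G^{\mp L}(t\pm L,0)$ are defined on $V^\pm$, and consecutive ones differ by $O(|t\pm L|^{C_1-N/p})$. They converge to parametrized invariant curves $(t,0)+O(|t|^{-N'})$, where $N'\to\infty$ as $N\to\infty$.

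Over slightly smaller domains these curves are graphs $w=w^\pm(s)$. There are $2p$ of them, alternating around $s=0$. After a full turn $t$ changes by a constant, which does not affect the construction.

*Comparison with partial sums.* Take $t$ large with bounded real part, and put $J=\lfloor|t|\rfloor$. Fix any $A$. Since $\hat w$ has type zero, on $|s|\le2AJ^{-1/p}$ the polynomials $w_J$ tend uniformly to zero as $J\to\infty$, and their derivatives tend to $\hat w'(0)$. The invariance defect $\delta_J$ of the graph of $w_J$ vanishes to order at least $J$. By the Schwarz lemma,
$$|\delta_J(s)|\le(|s|J^{1/p}/A)^J\qquad(|s|\le AJ^{-1/p}).$$

Follow the forward orbit of the point of $w^+$ over $t$. Its $j$-th point has coordinate $s_j$ with $t_j=t(s_j)=t+j+O(1)$. Its vertical distance $d_j$ from the graph of $w_J$ satisfies
$$d_j\le(1+C/|t_j|)\big(d_{j+1}+|\delta_J(s_j)|\big),$$
with $C$ independent of $N$ and $J$. Also $d_j=O(j^{-N'})$ as $j\to\infty$. For $N$ large, (16) gives $d_0\le(C/A)^J$. The same holds for $w^-$.

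*Gluing.* The difference of adjacent graphs is bounded and holomorphic on a region $\pm\operatorname{Im}t>R'+2|t|^{1/2}$. On the imaginary axis it decays faster than every exponential. Substitute $t=\pm i(\zeta+C\zeta^{1/2}+R'')$, with $C,R''$ large. This gives a bounded holomorphic function on $\operatorname{Re}\zeta>0$ with superexponential decay on the positive axis. It vanishes by the Phragmén–Lindelöf principle.

The graphs therefore glue to a bounded holomorphic function on a punctured disc. By the comparison with $w_J$, its Taylor series at $0$ is $\hat w$. ∎

### 5.2. Convergence to every order along the separatrix

Set $x=s^2$, $y=s^nq$, $\varepsilon=s^De$, with $q$ near either root $q_0$ of $q^2/2+b=0$. In the variables $(s,q-q_0,e)$, the family $F$ has the form in Lemma 9, with $f(0)=q_0/2$. By Proposition 8,
$$\tilde h=s^{-2n}h=q^2/2+b+O(s)$$
has type zero as a series in $s$. By Lemma 1, so does the formal invariant curve $\{\tilde h=0,\ e=0\}$. By Lemma 9 this curve is a convergent graph $q=q(s)$.

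Put $w=(q-q(s),e)$, and let $G_0$ be the map induced on the curve $w=0$. Let $Y_L(s)$ be the vector of coefficients of $\tilde h$ of degree $L$ in $w$. It has type zero by Lemma 1. If the coefficients of lower degree converge, the identity $h\circ F=h$ gives
$$Y_L(G_0(s))=Y_L(s)+s^p\big(A_L(s)Y_L(s)+B_L(s)\big)$$
with $A_L,B_L$ holomorphic. Thus the graph of $Y_L-Y_L(0)$ is invariant under a map of the form in Lemma 9. By induction every $Y_L$ converges.

In fact they converge on a common disc. Writing $\tau=s^{-p}$, we have $\tau\circ G_0^{\pm1}=\tau\pm a(s)+O(s^{p+1})$ with $a(0)\ne0$. Hence
$$|\tau\circ G_0|^2+|\tau\circ G_0^{-1}|^2=2|\tau|^2+2|a(0)|^2+O(|s|).$$
So there is $r_0>0$ such that
$$\min\big(|G_0(s)|,|G_0^{-1}(s)|\big)<|s|\qquad(0<|s|\le r_0).\tag{17}$$
Decrease $r_0$ so that the images under $G_0^{\pm1}$ of the discs $|s|<r$, $r\le r_0$, are convex. Their intersections with these discs are then connected.

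If the $L$-jet of $h$ along the curve is holomorphic on $|s|<r<r_0$, then by (17) one of the identities $h=h\circ F^{\pm1}$ continues it across each boundary point. Thus all $Y_L$ are holomorphic on $|s|<r_0$. Decrease $r_0$ again so that $\partial_q\tilde h\neq0$ on the curve and the two choices of $q_0$ give disjoint curves.

Put $\nu=(E,\varepsilon)$. Solving $h=E$ along the two curves gives series $y=y_\pm(s,\nu)$ in $\nu$. Their coefficients are meromorphic on $|s|<r_0$, with poles only at $0$. The formal Weierstrass polynomial of $h-E$ with respect to $y$ is
$$\hat P=y^2+\hat a_1(x,\nu)y+\hat a_0(x,\nu)=(y-y_+)(y-y_-).$$
Since $\hat a_0,\hat a_1$ are power series in $(x,\nu)$, each of their coefficients in $\nu$ is holomorphic on $|x|<r_0^2$.

### 5.3. A convergent family of invariant curves

Fix $r<r_0$. Let $\mathcal P$ be the affine Banach space of monic quadratic polynomials in $y$ whose coefficients are absolutely convergent power series on $|x|\le r^2$. Then $\hat P$ is a formal series in $\nu$ with values in $\mathcal P$. Let $P_0$ be its constant term. We express invariance as a fixed point equation with compact derivative.

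For each sign $\pm$ and each point of the circle $|s|=r$, use (17) to choose $\sigma\in\{1,-1\}$ such that $G_0^\sigma$ maps a neighbourhood of the point into a smaller disc. For $s$ in this neighbourhood and $(P,\varepsilon)$ near $(P_0,0)$, the equation
$$P\big(F_\varepsilon^\sigma(s^2,y)\big)=0$$
has a unique simple root near $y_\pm(s,0)$. Take a finite cover of the circle and patch these roots by a fixed smooth partition of unity, obtaining functions $\tilde y_\pm(s)$. In the coefficients of $(y-\tilde y_+)(y-\tilde y_-)$ keep only the Fourier modes $s^{2j}$, $j\ge0$.

This defines a holomorphic map $\mathcal T(P,\varepsilon)$ with values in $\mathcal P$. It factors through the restriction of $P$ to a smaller disc, so $\partial_P\mathcal T$ is compact. Formal invariance of $\hat P=0$ gives $\hat P=\mathcal T(\hat P,\varepsilon)$.

The operator $\mathrm{id}-\partial_P\mathcal T(P_0,0)$ is Fredholm. Project the fixed point equation onto its range and apply the implicit function theorem. This gives a holomorphic map $\Gamma(c,\varepsilon)$, with $c$ in the finite-dimensional kernel, such that
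$$\hat P=\Gamma(\hat c(\nu),\varepsilon)$$
for a formal series $\hat c$ without constant term.

Since $h-E$ is a unit times $\hat P$, we have $\partial_E\hat P(0)\ne0$. Choose $s_1\ne0$ so close to zero that $\partial_E\hat P|_{\nu=0}$ does not vanish on the curve over $|s|\le2|s_1|$. For $P=\Gamma(c,\varepsilon)$, let $y(s;P)$ be the root of $P$ near $y_+(s,0)$. Require that
$$P\big(F_\varepsilon(s^2,y(s;P))\big)=0\qquad\text{for }s\text{ near }s_1.$$
The Taylor coefficients at $s_1$ give analytic equations in $(c,\varepsilon)$. Finitely many of them suffice, by Noetherianity. They have the formal solution $\hat c(\nu)$. By [A] they have a convergent solution with the same $1$-jet.

We obtain a holomorphic function $P(x,y,E,\varepsilon)$. By the choice of $s_1$, the equation $P=0$ can be solved as $E=\mathcal J(z,\varepsilon)$ near the curve over $|s|\le2|s_1|$. The identity $\mathcal J\circ F=\mathcal J$ holds near the point over $s_1$, and by analytic continuation it holds near the origin. Finally, $\mathcal J(\cdot,0)$ vanishes exactly on $P_0=0$, so it is not constant. This proves $4\Rightarrow5$.

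## 6. End of the proofs and complements

**Proof of $5\Rightarrow6$.** Let $\mathcal J$ be a first integral. The identity $(\exp X_h-1)\mathcal J=0$ implies $X_h\mathcal J=0$, since $(\exp X_h-1)/X_h$ is formally invertible. Divide the Hamiltonian field $X_{\mathcal J}$ by the greatest common divisor of its components, obtaining an analytic field $X$. The fields $X$ and $X_h$ are parallel, and each has coprime components in the formal ring. So $X_h=uX$ for a formal unit $u$. Consequently
$$F(z)=\Phi_X^{\hat\tau(z)}(z),\qquad\hat\tau=\int_0^1u\circ\Phi_h^t\,dt.$$
By [A] this equation has a convergent solution $\tau$ with the same constant term as $\hat\tau$. Subtracting the $x$-components of the two equations gives
$$(\tau-\hat\tau)\int_0^1(Xx)\circ\Phi_X^{\hat\tau+t(\tau-\hat\tau)}\,dt=0.$$
At $\varepsilon=0$ the integral has linear part $y/u(0)$. Thus $\hat\tau=\tau$ converges.

Since $uX$ is divergence-free, $X$ preserves $u\,dx\wedge dy$. That is, $u(\Phi_X^\sigma z)\det D\Phi_X^\sigma(z)=u(z)$. Together with $1=\int_0^{\tau(z)}d\sigma/u(\Phi_X^\sigma z)$, this gives
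$$u(z)=\int_0^{\tau(z)}\det D\Phi_X^\sigma(z)\,d\sigma.$$
So $u$ converges, and hence so does $h$. Item 6 follows from (1).

**The remaining implications.** The implications $6\Rightarrow2\Rightarrow1\Rightarrow4$ and $2\Rightarrow3$ are immediate. Assume item 3. The linear part of the analytic vector field is nilpotent, since it is traceless and its exponential is a non-trivial Jordan block. By uniqueness of the formal generator, $h\circ\psi$ converges for some formal canonical $\psi$. Choose an analytic canonical $\psi_1$ agreeing with $\psi$ to high order. Then $\psi\circ\psi_1^{-1}$ is near-identity and satisfies item 4. This completes the proof of Theorem B. ∎

**Proof of Corollary C.** We use the Liouville argument familiar from Ushiki's theorem on separatrices. Suppose that $U(x,0)$ has type zero. By Theorem B applied to $F_0$, the series $h(z,0)$ converges. On a branch of $h=0$ the flow is $\dot s=cs^{p+1}+\cdots$, with $c\neq0$. So there is a non-constant solution $z(t)$ tending to $0$ on a sector at infinity of opening greater than $2\pi$, centred on the negative axis.

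The relation $z(t+1)=F_0(z(t))$ extends this solution from a left half-plane to an entire function. By the identity theorem, the entire function agrees with $z(t)$ on the whole sector. It is therefore bounded, hence constant, which is a contradiction. So the type of $U(x,0)$ is positive, and it is finite by Theorem A. Since $x^k$ has weight $2k$, this is the stated estimate. ∎

**The multiplier $-1$.** Suppose that $DF_0(0)$ is a non-trivial Jordan block with eigenvalue $-1$, and that $0$ is an isolated fixed point of $F_0^2$. The normal form of [GG, Theorem 3] is $-\Phi^1_{y^2/2+U}$, with $U$ even in $x$. Even potentials are balanced, so the balanced potential of $F^2$ is $2U(\sqrt2x,\varepsilon)$. Moreover, $F$ has a non-trivial first integral exactly when $F^2$ does: use $\mathcal J+\mathcal J\circ F$ or $\mathcal J\cdot(\mathcal J\circ F)$. Hence the potential of [GG] itself converges if $F$ is analytically integrable, and has finite positive type otherwise.

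**Reality is necessary.** Let $F_\varepsilon$ be the complex time-one map of $H_0+\varepsilon e^{2\pi it}x$. For $l\ge1$ the operators $2\pi il+X_{H_0}$ are invertible on formal series. The perturbation can therefore be removed order by order in $\varepsilon$, using generators with only positive harmonics in $t$. No time-independent term is ever created. So the normal form is exactly $H_0$.

However, the coefficient of $\varepsilon$ in $h$ is $(2\pi i+X_{H_0})^{-1}y$. On the separatrix, parametrized by time $\tau$ with $y=c\tau^{-n/p}$, it equals
$$c\sum_{k\ge0}\frac{\Gamma(k+n/p)}{\Gamma(n/p)\,(2\pi i)^{k+1}}\;\tau^{-k-n/p},$$
which diverges. Thus $2\Rightarrow6$ fails for complex families.
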